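\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{nul}{}[subsection]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{subsection}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Fbar}{\overline{\mathbf{F}}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\HH}{\mathrm{HH}}
\DeclareMathOperator{\Ext}{Ext}
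\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{$G$-spectra of elementary abelian defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feng, Treumann and Yuan asked whether Brou\'e's Abelian Defect Conjecture holds over the $p$-complete sphere spectrum, and proved that it does for cyclic defect groups. We treat elementary abelian defect groups, of any rank and at any prime. A derived equivalence between two such blocks over a sufficiently large finite field lifts to the sphere if and only if it lifts modulo $p^2$. Moreover, if such a block satisfies Brou\'e's Conjecture over $\Fbar$, then it satisfies it over an unramified extension of the sphere.
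\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Brou\'e's Abelian Defect Conjecture \cite{Bro90} says that a block of a finite group with abelian defect group $D$ is derived equivalent to its Brauer correspondent. It can be posed over each of the rings
\[
\bS_q \longrightarrow \bZ_q \longrightarrow \bZ_q/p^2 \longrightarrow \bF_q \longrightarrow \Fbar ,
\]
where $\bZ_q$ is the ring of Witt vectors of $\bF_q$ and $\bS_q$ is the corresponding unramified extension of the $p$-complete sphere spectrum. By base change, each version implies those to its right.

The version over $\bS_q$ was put forward as a question by Feng, Treumann and Yuan \cite{FTY}. They proved it for cyclic $D$, by lifting a particular two-term complex of Rouquier. They also pointed out that they did not know how to lift the complexes that have been found for noncyclic $D$.

This paper shows that, for elementary abelian $D$, no information about the complex is needed. Every derived equivalence modulo $p^2$ gives one over the sphere, and for each block with such a defect group the five versions of the conjecture are equivalent, provided $q$ may be enlarged. The statements are in \S\ref{ss:statements}. We do not prove Brou\'e's Conjecture itself. Abelian defect groups of exponent greater than $p$ are not covered, so the theorem of \cite{FTY} for cyclic groups of order at least $p^2$ is not a special case of ours.

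In \S\ref{sec:HH} we prove a rigidity property of the Steenrod operations on the Hochschild cohomology of a block. In \S\ref{sec:descent} we use it to descend bimodules along $\bS_q\to\bF_q$. In \S\ref{sec:broue} we show that an equivalence with a Brauer correspondent can always be adjusted so that it lifts modulo $p^2$.

\section{Brou\'e's Conjecture over fields and over the sphere}

\subsection{Coefficients and bimodules}
Throughout, $\bF_q$ contains a primitive $n$th root of unity whenever one of the groups under discussion has an element of order $n$ prime to $p$. The blocks of $\bS_q[G]$ then correspond to those of $\Fbar[G]$ \cite[\S 4.6]{FTY}. Let $b$ and $b'$ be blocks of finite groups $G$ and $G'$. For a commutative $\bS_q$-algebra spectrum $T$, put
\[
B_T=T[G]b,\qquad B'_T=T[G']b'.
\]
A $T$-linear equivalence $\LMod(B'_T)\cong\LMod(B_T)$ between the $\infty$-categories of left modules is the same as an invertible $(B_T,B'_T)$-bimodule. For discrete $T$ these are the two-sided tilting complexes, and one exists whenever the two $T$-algebras are derived equivalent \cite{Ric91a}. A \emph{lift} of a bimodule along $\tilde T\to T$ is a bimodule over $\tilde T$ whose derived base change is the given one.

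An equivalence over $\bS_q$ automatically respects the subcategories $\LMod^{\omega}$ of perfect modules and $\LMod^{\mathrm{ft}}$ of modules that are perfect over $\bS_q$ \cite[Proposition 4.6.1]{FTY}.

\subsection{An example}\label{ss:example}
Not every equivalence over $\bF_q$ lifts. Write $\bF_q[C_p]=\bF_q[z]/(z^p)$, where $1+z$ generates $C_p$. The automorphism $z\mapsto\lambda z$ lifts modulo $p^2$ only if $\lambda\in\bF_p$. One can see this in Hochschild cohomology. The automorphism rescales the generators in degrees $1$ and $2$ by $\lambda^{-1}$ and $\lambda^{-p}$, modulo $z$, and the Bockstein carries the first generator to the second.

An equivalence that lifts to the sphere must commute with all Steenrod operations, and must satisfy infinitely many higher conditions besides. For elementary abelian defect groups, all of these turn out to follow from the existence of a lift modulo $p^2$.

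\subsection{Results}\label{ss:statements}
The following is proved as Theorem \ref{thm:lift}.

\begin{thmA}
Let $b$ and $b'$ be blocks with elementary abelian defect groups. An invertible $(B_{\bF_q},B'_{\bF_q})$-bimodule lifts to an invertible bimodule over $\bS_q$ if and only if it lifts to $\bZ_q/p^2$. If $p$ is odd, every invertible bimodule over $\bZ_q$ lifts to $\bS_q$.
\end{thmA}

In particular, for every $p$, two such blocks that are derived equivalent over $\bZ_q$ have equivalent module categories over $\bS_q$. In the situation of Brou\'e's Conjecture, the hypothesis modulo $p^2$ can be dropped as well. This is Theorem \ref{thm:last}:

\begin{thmB}
Let $b$ be a block of $G$ with elementary abelian defect group $D$, and let $c$ be its Brauer correspondent. If $\Fbar[G]b$ and $\Fbar[N_G(D)]c$ are derived equivalent, then for some $q$ there is an $\bS_q$-linear equivalence
\[
\LMod(\bS_q[G]b)\cong\LMod(\bS_q[N_G(D)]c),
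\]
which respects $\LMod^{\omega}$ and $\LMod^{\mathrm{ft}}$.
\end{thmB}

Thus the Question of \cite[\S 2.6]{FTY} has a positive answer, for suitable $q$, whenever $D$ is elementary abelian and the conjecture is known over a field. Examples of unbounded rank are the blocks with abelian defect group of the symmetric groups \cite{CR08}, the spin blocks with abelian defect group of their double covers for odd $p$ \cite{KL,BK,ELV}, and the $p$-blocks of $\mathrm{SL}_2(p^n)$ \cite{Oku00,Yos09}. Base change to $\bZ_q$ gives a purely algebraic consequence: for elementary abelian defect groups, Brou\'e's Conjecture in characteristic $p$ implies its $p$-adic form.

\subsection{Lifting complexes vs.\ descending them}\label{ss:compare}

{\it Lifting term by term.} Rickard \cite{Ric96} showed that splendid equivalences, which are given by complexes of $p$-permutation bimodules, lift from $\bF_q$ to $\bZ_q$. The proof in \cite{FTY} is of the same kind: $p$-permutation modules lift to $\bS_q$, and Rouquier's complex has a single differential, with projective source. Arguments like these need a complex of a special shape. An abstract derived equivalence does not come with one, and for nonabelian defect groups there may be none \cite{Hua26}. Equivalences over a field have also been lifted to $\bZ_q$ by classifying the lifts of a specific algebra, as Eisele \cite{Eis14} did for $\mathrm{SL}_2(p^n)$.

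{\it Descent.} We put a descent datum for $\bS_q\to\bF_q$ on the bimodule, using Bousfield's obstruction theory \cite{Bou89}. All but the first two obstructions lie in groups that vanish by the theorem of Adams, Gunawardena and Miller \cite{AGM}. The first two are not additive. The first says that the bimodule is invariant under the Steenrod algebra, and we handle it with the Gerstenhaber bracket. The second is a multiplicative $2$-cocycle, and we handle it with a determinant. The idea of recovering an $\bF_p$-structure from the equation $P^1t=t^p$, used in Lemma \ref{lem:linear}, goes back to Adams and Wilkerson \cite{AW80}.

\section{Hochschild cohomology and Steenrod operations}\label{sec:HH}

In \S\ref{ss:elab}--\ref{ss:perm} we collect facts about the cohomology of elementary abelian groups and of permutation modules. In \S\ref{ss:layers} we filter the Hochschild cohomology of a block and compute brackets on the layers. In \S\ref{ss:two} we compare two blocks, and in \S\ref{ss:rigid} we prove the main result of the section, Theorem \ref{thm:rigid}. Here $k=\Fbar$. Standard block theory is used as in \cite{Lin18}.

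\subsection{Elementary abelian groups}\label{ss:elab}
Let $V$ be elementary abelian with basis $d_1,\dots,d_s$, and put $H_V=H^*(V;k)$. Let $u_j\in H^1_V$ be the dual basis, let $t_j=\beta u_j$, and put $S_V=k[t_1,\dots,t_s]$. Then $H_V$ is free over $S_V$ on the square-free monomials in the $u_j$. For $v\in k\otimes V$, let $\iota_v$ be the $S_V$-linear derivation of degree $-1$ with $\iota_v u_j=u_j(v)$. These operators anticommute and square to zero.

The Steenrod algebra $\cA$ acts $k$-linearly on $H_V$. When $p=2$, we write $P^n$ for $\mathrm{Sq}^{2n}$. The Milnor primitives act by
\[
Q_l=\sum_j t_j^{p^l}\iota_{d_j}\qquad(l\geq0).
\]
The Moore matrix $(t_j^{p^l})$, with $l$ running over any $s$ consecutive values, has nonzero determinant. Hence $S_V$ is the common kernel of the $Q_l$. For any $\cA$-module $N$ we write $N^{\pol}$ for this common kernel, and call its elements \emph{polynomial}. It is a module over $\cP=\cA/(\beta)$.

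We grade Ext groups so that $\Ext^{0,t}_\cA(\bF_p,N)\subset N^{-t}$.

\begin{thm}[Adams--Gunawardena--Miller \cite{AGM}; see also \cite{LZ87}]\label{thm:AGM}
$\Ext_\cA^{n,t}(\bF_p,H_V)=0$ whenever $t<n$.
\end{thm}

\begin{lem}\label{lem:top}
Let $N$ be a $\cP$-module containing $S_V$, let $f\in N^0$, and let $m>0$. Suppose that $P^af=0$ for $0<a<m$ and that $P^mf\in S_V$. Then $P^mf=0$. In particular $\Ext^{1,0}_\cP(\bF_p,S_V)=0$.
\end{lem}

\begin{proof}
Put $n=(p-1)m$. The Adem relation writes $P^nP^m$ as a combination of the $P^{n+m-a}P^a$ with $0\leq a\leq n/p<m$. The coefficient for $a=0$ is $\pm\binom{n-1}{n}=0$. So $P^nP^mf=0$. But $P^mf$ is a polynomial of degree $n$ in the $t_j$, and on such polynomials $P^n$ is the injective substitution $t_j\mapsto t_j^p$.

For the last statement, take an extension of $\bF_p$ by $S_V$ and let $f$ lift $1$. By induction on $m$, every $P^m$ with $m>0$ kills $f$.
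\end{proof}

\subsection{Permutation modules}\label{ss:perm}
Let $U$ be a $p$-permutation $kG$-module whose indecomposable summands have elementary abelian vertices. The Steenrod algebra acts on $H^*(G;U)$ naturally in $U$, since maps between permutation modules induce combinations of restrictions and transfers.

Let $V\subset G$ be elementary abelian, and write $U(V)$ for the Brauer quotient. Transfers into $H_V$ from proper subgroups vanish. So restricting to $V$ and projecting onto the fixed points of a permutation basis gives a natural map
\[
\rho_V:H^*(G;U)\to H_V\otimes U(V).
\]
It is $\cA$-linear and respects products. Let $I_s\subset H^*(G;U)$ consist of the elements whose support over $H^*(G;k)$ has dimension at most $s$.

\begin{lem}\label{lem:perm}
The filtration $0=I_{-1}\subset I_0\subset\cdots$ splits over $\cA$. The maps $\rho_V$ induce an isomorphism
\[
I_s/I_{s-1}\cong\bigoplus_V \Tr_V^{N_G(V)}\bigl(H_V\otimes U(V)\bigr),
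\]
where $V$ runs over the conjugacy classes of elementary abelian subgroups of rank $s$. As an $\cA$-module, this layer is a retract of a finite sum of copies of $H_V$.
\end{lem}

\begin{proof}
It suffices to treat $U=k[G/V']$ and its summands. Then $H^*(G;U)=H_{V'}$ lies in the single layer $s=\mathrm{rank}\,V'$, and $\rho_{V'}$ identifies it with the term $V=V'$. The other terms vanish. Indeed $U(V)=0$ unless $V$ is subconjugate to $V'$. If it is properly subconjugate, then each point of $(G/V')^V$ is fixed by a larger $p$-group that centralizes $V$, so the transfer is zero.
\end{proof}

In particular, polynomial elements of $H^*(G;U)$ have even degree, and a polynomial element of a layer lifts to a polynomial element of $I_s$.

\subsection{The layers of Hochschild cohomology}\label{ss:layers}
Let $B=kGb$ have elementary abelian defect group $D$ of rank $r$. Fix a maximal Brauer pair $(D,e_D)$, with subpairs $(V,e_V)$. Its inertial quotient $E=N_G(D,e_D)/C_G(D)$ is a $p'$-subgroup of $\GL(D)$. Put
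\[
H=H_D,\qquad S=S_D,\qquad \cH=\HH^*(B)=H^*(G;B),
\]
where $G$ acts on $B$ by conjugation. The Gerstenhaber bracket on $\cH$ is given by the Batalin--Vilkovisky formula
\begin{equation}\label{eq:BV}
\pm[x,y]=\Delta(xy)-\Delta(x)y-(-1)^{|x|}x\Delta(y).
\end{equation}
We use the description of $\Delta$ in \cite{BKL21}. It preserves the decomposition $\HH^*(kG)=\bigoplus_gH^*(C_G(g);k)$. On the summand of $g$ it is the derivation $\Delta_g$ induced by the homomorphism $\bZ\times C_G(g)\to C_G(g)$, $(n,h)\mapsto g^nh$. This derivation depends only on the $p$-part $g_p$. It commutes with Steenrod operations and with restriction, and on an elementary abelian subgroup containing $g_p$ it is $\iota_{g_p}$.

It follows that $\Delta$ preserves each $I_s$, since it is linear over $p$th powers in $H^{\mathrm{even}}(G;k)$. It also follows that $\Delta$ kills the subring $\cH^\pol$, which has no odd elements. Hence $[\cH^\pol,\cH^\pol]=0$.

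Put $Z_V=\Tr_V^{C_G(V)}(kC_G(V)e_V)$. The groups $N_G(V,e_V)/C_G(V)$ have order prime to $p$, so Lemma \ref{lem:perm} gives
\begin{equation}\label{eq:layers}
I_s/I_{s-1}\cong\bigoplus_V\,(H_V\otimes Z_V)^{N_G(V,e_V)},
\end{equation}
where $V$ runs over the subgroups of $D$ of rank $s$, up to $E$-conjugacy.

Elements of $Z_V$ are supported on those $g$ for which $V$ is a Sylow subgroup of $C_G(V)\cap C_G(g)$, and such $g$ have $g_p\in V$. Block idempotents preserve the span of the class sums in each $p$-section \cite{Iiz61}. So $Z_V$ is graded by $g_p\in V$, and is therefore free over $kV$. On the part of $H_V\otimes Z_V$ of grade $d\in V$, the operator $\Delta$ is $\iota_d$.

For $V=D$ we have $Z_D=Z(kC_G(D)e_D)=kD\,e_D$. The top layer is therefore a surjection of Gerstenhaber algebras
\[
\rho:\cH\to(H\otimes kD)^E,\qquad \rho(x)=\sum_{d\in D}x_d\otimes d,
\]
with kernel $I_{r-1}$. For each $V\subset D$, choose a projection $\pi:D\to V$ that kills $[D,C_E(V)]$.

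\begin{lem}\label{lem:action}
An element $x\in\cH$ acts on $H_V\otimes Z_V$ as multiplication by $\sum_d x_d|_V\otimes\pi(d)$. If $Z_V\neq0$, then $\pi$ commutes with every $E$-equivariant endomorphism of $k\otimes D$.
\end{lem}

\begin{proof}
The block $kC_G(V)e_V$ has defect group $D$ and hyperfocal subgroup $[D,C_E(V)]$. We must show that a central element $\zeta$ of this block acts on $Z_V$ as $\pi(\Br_D\zeta)$.

Let $\Lambda$ be a source algebra. By Puig's theorem \cite{Pui00}, $\Lambda$ has a $D$-stable unital subalgebra $\Lambda_1$, containing the hyperfocal subgroup, such that $\Lambda=\bigoplus\Lambda_1d$, with $d$ running over the cosets of that subgroup in $D$. Put $\Lambda_0=\Lambda_1\cdot\ker\pi$. As $V$ is central, $\Lambda=kV\otimes\Lambda_0$. The Brauer quotient $\Lambda(D)$ is $kD$, so $\Lambda_0(D)=k[\ker\pi]$. Thus $\pi\circ\Br_D$ is the $kV$-algebra map $Z(\Lambda)\to kV$ that kills the radical of $Z(\Lambda_0)$.

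The ideal $Z_V$ is the Higman ideal of the block as an algebra over $kV$. This is a Morita invariant, so it is $kV$ tensored with the Higman ideal of the symmetric algebra $\Lambda_0$. The latter lies in the socle of $\Lambda_0$, and the first claim follows.

By Lemma \ref{lem:perm}, every element of $C_D(C_E(V))$ has the form $\Br_D\zeta$. If $Z_V\neq0$ then $kV$ acts faithfully on it, so the restriction of $\pi$ to $C_D(C_E(V))$ does not depend on the choice of $\pi$. This forces $V=1$ or $V=C_D(C_E(V))$. So $\pi$ is either zero or the average over $C_E(V)$.
\end{proof}

Together with \eqref{eq:BV}, the lemma gives
\begin{equation}\label{eq:sqzero}
I_s\cdot I_s\subset I_{s-1}\quad\text{and}\quad[I_s,I_s]\subset I_{s-1}\qquad\text{for } s<r.
\end{equation}
It also shows that for $x\in\cH^\pol$, the operator $[x,-]$ acts on \eqref{eq:layers}, up to sign, as
\[
\kappa_x=\sum_{d\in D}x_d|_V\,\iota_{\pi(d)}\otimes\pi(d).
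\]
The operators $\kappa_x$ depend only on $\rho(x)$. They anticommute and square to zero.

\begin{dfn}
The \emph{linear part} of $x=\sum x_d\otimes d\in(S\otimes kD)^E$ is the same sum, read in $S\otimes_{\bF_p}D$. An element $x$ of degree $2p^l$ is \emph{nondegenerate, with matrix} $\sigma\in\GL(k\otimes D)$, if its linear part is $\sum_jt_j^{p^l}\otimes\sigma(d_j)$. We use the same words for $x\in\cH^\pol$ when they apply to $\rho(x)$.
\end{dfn}

The matrix $\sigma$ does not depend on the basis $d_j$, and it commutes with $E$. Let $J$ denote the radical of $kV$ or of $kD$, as appropriate. Choose the basis so that $d_1,\dots,d_s$ span $V$. By Lemma \ref{lem:action}, for nondegenerate $x$,
\begin{equation}\label{eq:koszul}
\kappa_x\ \text{ acts on }\ H_V\otimes(J^aZ_V/J^{a+1}Z_V)\ \text{ as }\ \sum_{j=1}^s t_j^{p^l}\iota_{\sigma(d_j)},
\end{equation}
and if $Z_V\ne0$ then $\sigma(d_1),\dots,\sigma(d_s)$ is a basis of $k\otimes V$.

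\begin{lem}\label{lem:koszul}
Let $x\in\cH^\pol$ be nondegenerate of degree $2p^l$. Let $y$ be an element of degree at most $2p^l$, in $\cH$ or in one of its layers. If $[x,y]=0$, then $y$ is polynomial.
\end{lem}

\begin{proof}
First let $y_0\in H_V$ have degree at most $2p^l$ and be killed by \eqref{eq:koszul}. The $t_j^{p^l}$ form a regular sequence and the $\iota_{\sigma(d_j)}y_0$ have degree less than $2p^l$. So all $\iota_{\sigma(d_j)}y_0$ vanish, and $y_0\in S_V$.

In general, this shows that the leading term of $y$, for the filtration by the $I_s$ refined by powers of $J$, is polynomial. Subtract a polynomial element with the same leading term and repeat.
\end{proof}

Nondegenerate elements exist. Choose an $E$-equivariant section of $J\to J/J^2=k\otimes D$, and let $z_j\in kD$ be the image of $d_j$. Choose an ``Euler derivation'' $\eu\in\cH^1$ with $\rho(\eu)=\sum u_j\otimes z_j$. Then
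\[
\rho(Q_l\eu)=\sum_j t_j^{p^l}\otimes z_j .
\]
Since $\cH$ embeds in a sum of modules $H_V$, the element $Q_l\eu$ is polynomial, and it is killed by $P^a$ for $0<a<p^l$.

\subsection{Comparing two blocks}\label{ss:two}
Let $B'$ be a second block with elementary abelian defect group, and use primes for the objects attached to it. Let $\theta:\cH'\to\cH$ be an isomorphism of Gerstenhaber algebras. Put
\[
x_l=\theta(Q_l\eu')\in\cH^{2p^l}.
\]
Then $[x_l,x_m]=0$ for all $l$ and $m$.

Dimensions of supports can be computed over $\cH$ itself, so $\theta$ induces an isomorphism
\begin{equation}\label{eq:toplayers}
(H'\otimes kD')^{E'}\cong(H\otimes kD)^E.
\end{equation}
Let $\bar H$ be $H$ modulo its nilradical. By \eqref{eq:sqzero}, the reduced quotient of $\cH$ is $\cH_{\mathrm{red}}=\bar H^E$. Its subring $S^E$ is the whole ring if $p$ is odd, and the subring of squares if $p=2$. In both cases $\theta$ identifies $S'^{E'}$ with $S^E$.

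\begin{lem}\label{lem:linear}
The element $\rho(x_l)$, taken modulo the $u_j$ if $p$ is odd, is a nondegenerate element of $(S\otimes kD)^E$. If the identification $S'^{E'}=S^E$ commutes with $P^1$, then its matrix is independent of $l$.
\end{lem}

\begin{proof}
Let $\tilde S$ be the normalization of an irreducible component of $S\otimes_{S^E}S'$. It is a nonnegatively graded normal domain with $\tilde S^0=k$, finite over both $S$ and $S'$. Its fraction field $F$ is Galois over that of $S^E$, with a group $\tilde E$ that surjects onto $E$ and $E'$.

Suppose $p$ is odd. After inverting the elements that are not nilpotent, $E$ acts freely on the spectrum of $S$. The kernel of $(H\otimes kD)^E\to(S\otimes kD)^E$ is then generated by the odd elements, and $(S\otimes J^a)^E$ becomes the $a$th power of the nilradical. These ideals are the preimages of their localizations, so \eqref{eq:toplayers} respects them and induces
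\[
(S'\otimes\gr kD')^{E'}\cong(S\otimes\gr kD)^E .
\]
Extending scalars gives an $\tilde E$-equivariant algebra isomorphism
\[
\varphi:F\otimes\gr kD'\to F\otimes\gr kD .
\]
On $\gr^1$ it is a matrix whose entries are homogeneous of degree zero.

We claim that these entries are regular at every height one prime $\mathfrak p$ of $\tilde S$. The inertia group $I\subset E'$ of $\mathfrak p\cap S'$ is a $p'$-subgroup of $\GL(D')$ that fixes a hyperplane pointwise, so it is cyclic of order dividing $p-1$. Let $z\in k\otimes D'$ be an eigenvector of $I$. Then $z^{p-1}$ is $I$-invariant. As $S'^{I}$ is \'etale over $S'^{E'}$ at this prime, $z^{p-1}$ lies in the $\tilde S_{\mathfrak p}$-span of $(S'\otimes\gr^{p-1}kD')^{E'}$. Hence $\varphi(z)^{p-1}$ is regular at $\mathfrak p$. But $\gr^{p-1}kD=\mathrm{Sym}^{p-1}(k\otimes D)$, so $\varphi(z)$ is regular too. The eigenvectors span $k\otimes D'$, which proves the claim. The entries therefore lie in $\tilde S^0=k$, and $\varphi$ restricts to an $\tilde E$-equivariant isomorphism $k\otimes D'\to k\otimes D$.

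Suppose $p=2$. The subrings of squares on the two sides of \eqref{eq:toplayers} are $S'^{E'}$ and $S^E$. The inertia groups above are now trivial. Tensoring \eqref{eq:toplayers} with $\tilde S$ over $S^E$ and taking reflexive hulls therefore gives
\[
\tilde S\otimes_{S'}H'\otimes kD'\cong\tilde S\otimes_SH\otimes kD.
\]
In degree zero this is an $\tilde E$-equivariant algebra isomorphism $kD'\to kD$. Let $\varphi$ be the map it induces on $J/J^2$.

In both cases $E$ and $E'$ act faithfully on $D$ and $D'$, so they are the same quotient of $\tilde E$. Hence $S=S'$ inside $\tilde S$. The element in the statement thus lies in $(S\otimes kD)^E$, and its linear part is $\sum_j(t'_j)^{p^l}\otimes\varphi(d'_j)$. The $t'_j$ are a basis of $S^2$, so it is nondegenerate.

Finally, two derivations of $S$ that agree on $S^E$ are equal, and the solutions of $P^1t=t^p$ in $S^2$ are the $\bF_p$-linear combinations of the $t_j$. Under the last hypothesis the $t'_j$ are such combinations, and so the matrix does not depend on $l$.
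\end{proof}

\begin{prop}\label{prop:poly}
Each $x_l$ is a nondegenerate element of $\cH^\pol$.
\end{prop}

\begin{proof}
We first show that $\rho(x_l)$ is polynomial. For $p=2$ this is part of Lemma \ref{lem:linear}. For odd $p$, grade $(H\otimes kD)^E$ by the degree in the $u_j$. The bracket lowers this degree by one. Let $x$ be the component of $\rho(x_l)$ of degree zero, and suppose $v$ is the next nonzero component. The equation $[x_l,x_l]=0$ gives $2[x,v]=0$. Then $v$ is polynomial by Lemma \ref{lem:koszul}, a contradiction.

Now suppose that for some $s<r$ and all $l$ we have $x_l=y_l+v_l$, with $y_l\in\cH^\pol$ and $v_l\in I_s$. Put $\kappa_l=\kappa_{y_l}$. By \eqref{eq:sqzero}, the equation $[x_l,x_m]=0$ gives $\kappa_lv_m+\kappa_mv_l=0$ in $I_s/I_{s-1}$. Therefore
\[
\kappa_m\kappa_lv_l=-\kappa_l\kappa_mv_l=\kappa_l\kappa_lv_m=0 .
\]
Taking $m$ large, Lemma \ref{lem:koszul} shows that $\kappa_lv_l$ is polynomial. It has odd degree, so it is zero. By the same lemma, $v_l$ is polynomial modulo $I_{s-1}$. So we may replace $s$ by $s-1$, and we conclude by descending induction.
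\end{proof}

\subsection{Rigidity of the Steenrod operations}\label{ss:rigid}
Write $P'^a=\theta P^a\theta^{-1}$ for the operations on $\cH$ that come from $B'$.

\begin{thm}\label{thm:rigid}
Let $m=p^i$ and $\delta\in\cH^{2m(p-1)+1}$. Suppose that $P'^a=P^a$ for $a<m$ and that $P'^m=P^m\pm[\delta,-]$. Then $\delta=0$.
\end{thm}

\begin{proof}
Elements of $S^E\otimes1$ have zero bracket with everything in $(H\otimes kD)^E$. So $P'^1$ and $P^1$ agree on $S^E\subset\cH_{\mathrm{red}}$, even when $m=1$. By Lemma \ref{lem:linear} and Proposition \ref{prop:poly}, the $x_l$ are polynomial and nondegenerate, with a common matrix $\sigma$. For $l>i$ they satisfy
\begin{equation}\label{eq:Px}
P^ax_l=0\quad(0<a<m),\qquad P^mx_l=\pm[x_l,\delta],
\end{equation}
with a sign independent of $l$.

Suppose $\delta\neq0$. Let $s$ be minimal with $\delta\in I_s$, and choose a summand $V$ of \eqref{eq:layers} in which $\delta$ has a nonzero component. Let $n$ be maximal such that this component lies in $H_V\otimes J^nZ_V$. Choose a linear functional on $kC_G(V)e_V$ that kills $J^{n+1}Z_V$ but not this component. Composing it with $e_V\rho_V$ gives an $\cA$-linear map $\lambda:\cH\to H_V$ with $\lambda(\delta)\neq0$. By \eqref{eq:koszul},
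\[
\lambda[x_l,\delta]=\pm\sum_{j=1}^st_j^{p^l}h_j,\qquad\text{where }h_j=\iota_{\sigma(d_j)}\lambda(\delta).
\]

The elements $\lambda(x_l)$ lie in $S_V$. Let $L$ be obtained from $S_V$ by inverting the Moore determinant. The action of $\cP$ extends to $L$ by the Cartan formula. There are unique $f_1,\dots,f_s\in L^0$ with
\[
\lambda(x_l)=\sum_{j=1}^s t_j^{p^l}f_j\qquad\text{for } i<l\leq i+s.
\]
For these $l$ and for $a\leq m$, the operation $P^a$ commutes with multiplication by $t_j^{p^l}$. Applying $\lambda$ to \eqref{eq:Px} and inverting the Moore matrix, we find
\[
P^af_j=0\quad(0<a<m),\qquad P^mf_j=\pm h_j .
\]
Thus $P^mf_j$ lies in $L\cap H_V=S_V$, and Lemma \ref{lem:top} gives $h_j=0$ for all $j$. So $\lambda(\delta)$ lies in $S_V$. This is impossible, since it is nonzero of odd degree.
\end{proof}

\section{Descending bimodules from $\bF_q$ to $\bS_q$}\label{sec:descent}

In \S\ref{ss:obstruction} we reduce the lifting problem to finding one isomorphism that satisfies a cocycle condition. We construct the isomorphism in \S\ref{ss:invariance}, arrange the cocycle condition in \S\ref{ss:cocycle}, and prove Theorem A in \S\ref{ss:proofA}.

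In this section $k=\bF_q$, and $B=B_k$ and $B'=B'_k$ have elementary abelian defect groups. The description of the top layer, \eqref{eq:sqzero} and Theorem \ref{thm:rigid} hold over $k$, as they can be checked over $\Fbar$. We fix an invertible $(B,B')$-bimodule $M$. It induces an isomorphism of Gerstenhaber algebras $\theta:\cH'\to\cH$ \cite{Kel04}.

\subsection{Descent data}\label{ss:obstruction}
Let $T^\bullet$ be the cosimplicial ring spectrum with $T^n=k\otimes_{\bS_q}\cdots\otimes_{\bS_q}k$, with $n+1$ factors. Then $\pi_*T^n=k\otimes\cA_*^{\otimes n}$, where $\cA_*$ is the dual Steenrod algebra. We write $d^j$ also for base change along the $j$th coface map.

The functor
\begin{equation}\label{eq:descent}
\Mod(\bS_q)^\omega\to\Tot\,\Mod(T^\bullet)^\omega
\end{equation}
is an equivalence. It is fully faithful because the Adams resolution of $\bS_q$ converges. For essential surjectivity, take an object of the target lying over $Y\in\Mod(k)^\omega$. The Adams spectral sequence for maps into it from the unit vanishes in stems below the lowest homotopy group of $Y$. So a class of lowest degree is realized by a map from a shift of the unit. Pass to the cofiber and induct on $\dim\pi_*Y$.

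For a graded commutative algebra $N$ with Steenrod action, or an $\cA$-stable ideal in one, put
\[
C^n(N)=\prod_{m\geq0}N^m\otimes(\cA_*^{\otimes n})_m .
\]
This cosimplicial ring is the cobar complex for $\Ext^{*,0}_\cA(\bF_p,N)$. The Hochschild cohomology spectrum of $B_T$ over $T$ is $(B_T)^{hG}$, and $\pi_0(B_{T^\bullet})^{hG}=C^\bullet(\cH)$. Likewise $\pi_t(B_{T^\bullet})^{hG}$ is the cobar complex for $\Ext_\cA^{*,t}(\bF_p,\cH)$.

\begin{prop}\label{prop:obstruction}
Suppose there is an isomorphism $\phi:d^1M\to d^0M$ of bimodules over $T^1$ that restricts to the identity over $k$, and that satisfies $d^1\phi=d^0\phi\circ d^2\phi$ up to homotopy. Then $M$ lifts to an invertible bimodule over $\bS_q$.
\end{prop}

\begin{proof}
Let $\cX^n$ be the space of objects of $\Fun(B(G\times G'),\Mod(T^n)^\omega)$. The hypothesis says that $M\in\cX^0$ lifts to $\Tot_2\cX^\bullet$.

The action of Hochschild cohomology identifies the endomorphisms of any invertible bimodule over $T$ with $(B_T)^{hG}$, compatibly with base change and with isomorphisms. The relevant components of $\cX^n$ are equivalent to components of a Picard space, so their Whitehead products vanish. By \cite{Bou89}, the remaining obstructions to lifting $M$ to $\Tot\cX^\bullet$ lie in the groups
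\[
\pi^{n+1}\pi_n\cX^\bullet=\Ext_\cA^{n+1,n-1}(\bF_p,\cH),\qquad n\geq2 .
\]
These vanish by Lemma \ref{lem:perm} and Theorem \ref{thm:AGM}. Each step alters only the last stage of the lift, so we obtain a point of $\Tot\cX^\bullet$. By \eqref{eq:descent} this is a perfect $\bS_q$-module $\tilde M$ with an action of $G\times G'$ that lifts $M$.

Base change to $k$ is conservative on perfect $\bS_q$-modules, so $\tilde M$ belongs to the blocks $b$ and $b'$. It is perfect on each side, by Nakayama's lemma, because $M$ is. It is then invertible by \cite[Proposition 3.7.2]{FTY}: its unit and counit maps become isomorphisms over $k$.
\end{proof}

\subsection{Invariance under the Steenrod algebra}\label{ss:invariance}

\begin{prop}\label{prop:invariance}
If $M$ lifts to $\bZ_q/p^2$, then $d^0M\cong d^1M$.
\end{prop}

\begin{proof}
Let $\Pic(T)$ be the group of isomorphism classes of invertible $(B_T,B_T)$-bimodules. The element $g=d^0M\otimes(d^1M)^{-1}$ of $\Pic(T^1)$ is trivial over $k$ and satisfies $d^1g=d^0g\cdot d^2g$. It suffices to show that $g$ is trivial over every truncation $\tau_{\leq n}T^1$, since the sets of trivializations are finite.

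Let $T$ be $T^1$ or $T^2$, and let $n\geq1$. Lifts of the unit bimodule along the square-zero extension $\tau_{\leq n}T\to\tau_{<n}T$ are classified by $\cH^{n+1}\otimes_k\pi_nT$; see for instance \cite{Bar22}. This extension splits as a map of $k$-modules, so every automorphism of the unit bimodule lifts. Hence, naturally in $T$,
\[
\ker\bigl(\Pic(\tau_{\leq n}T)\to\Pic(\tau_{<n}T)\bigr)=\cH^{n+1}\otimes_k\pi_nT .
\]

An element $\delta\otimes a$ of this kernel acts on $\cH\otimes_k\pi_{\leq n}T$ as $1\pm[\delta,-]\otimes a$. To see this, note that $k\oplus\Sigma^nk$ is the $n$-truncation of the free commutative $k$-algebra on a class $\varepsilon$ of degree $n$. So we may assume that $T=k\oplus\Sigma^nk$ and $a=\varepsilon$. The bimodule is then given by the $A_\infty$-automorphism $1+\varepsilon\delta$, which acts by conjugation on Hochschild cochains, viewed as coderivations. This is Keller's description of the bracket \cite{Kel04}.

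Suppose $g$ first becomes nontrivial over $\tau_{\leq n}T^1$, with class $\gamma\in\cH^{n+1}\otimes\cA_n$. A lift of $M$ modulo $p^2$ trivializes $g$ over $k\otimes_{\bZ_q/p^2}k$, which has the same $1$-truncation as $T^1$. So $n>1$.

The relation $d^1g=d^0g\cdot d^2g$ says that $\gamma$ is primitive in its second factor. The primitives of $\cA_*$ in degrees greater than $1$ are dual to the indecomposables $P^{m}$ with $m=p^i$. So $n=2m(p-1)$ and $\gamma=\delta\otimes a$, with $a$ dual to $P^m$.

The automorphism of Hochschild cohomology induced by $g$ is the ratio of the total Steenrod operation of $\cH$ and the one transported from $\cH'$ by $\theta$. Reading it modulo $\cA_{>n}$, we get the hypotheses of Theorem \ref{thm:rigid}. So $\delta=0$, a contradiction.
\end{proof}

\subsection{The cocycle condition}\label{ss:cocycle}
Suppose given an isomorphism $\phi:d^1M\to d^0M$. After composing with an automorphism of $M$, it restricts to the identity over $k$. Write $U^\bullet(N)\subset C^\bullet(N)^\times$ for the units whose component with $m=0$ is $1$. These are abelian pro-$p$ groups. The composite
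\[
c=(d^1\phi)^{-1}\circ d^0\phi\circ d^2\phi
\]
is a $2$-cocycle in $U^\bullet(\cH)$. Multiplying $\phi$ by an element of $U^1(\cH)$ changes $c$ by its coboundary.

Define $\bar C^\bullet$ and $\bar U^\bullet$ like $C^\bullet(H)$ and $U^\bullet(H)$, but with both $H$ and $\cA_*$ replaced by their reduced quotients.

\begin{lem}\label{lem:inject}
The map $H^2(U^\bullet(\cH))\to H^2(\bar U^\bullet)$ is injective.
\end{lem}

\begin{proof}
The kernel of $\cH\to H^E$ is filtered by the ideals $I_s$ with $s<r$ and by the preimages of the $(H\otimes J^a)^E$. Each layer has square zero, by \eqref{eq:sqzero}, and is a retract of a sum of modules $H_V$. Its contribution to $H^2(U^\bullet)$ is therefore a group $\Ext_\cA^{2,0}$, which vanishes by Theorem \ref{thm:AGM}. So $H^2(U^\bullet(\cH))$ injects into $H^2(U^\bullet(H^E))$. The latter injects into $H^2(U^\bullet(H))$, by taking the norm over the $p'$-group $E$. For $p=2$ we are done.

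For odd $p$, let $\fN^\bullet$ be the kernel of $C^\bullet(H)\to\bar C^\bullet$. We have $H^1(\bar C^\bullet)=\Ext_\cP^{1,0}(\bF_p,S)=0$ by Lemma \ref{lem:top}, and $H^2(C^\bullet(H))=0$ by Theorem \ref{thm:AGM}. So $H^2(\fN^\bullet)=0$.

Elements of $\fN^n$ are convergent sums $\sum w_a$, where each $w_a$ is a product of two odd elements of the free graded commutative algebra $H\otimes\cA_*^{\otimes n}$. This ideal has the usual divided powers of an exterior algebra, as one sees by lifting to characteristic zero. The resulting exponential is $\sum w_a\mapsto\prod(1+w_a)$. It is an isomorphism $\fN^n\to1+\fN^n$, and the formula shows that it is cosimplicial. Hence $H^2(1+\fN^\bullet)=0$, and $1+\fN^\bullet$ is the kernel of $U^\bullet(H)\to\bar U^\bullet$.
\end{proof}

To kill the image of $c$ we need a module whose rank is prime to $p$. Let $i\in B^D$ be a source idempotent belonging to $(D,e_D)$, and put $X=kGi\otimes_{kD}k$. Define $X'$ in the same way. Every $B$-module $Y$ is a summand of $kGi\otimes_{kD}iY$, so $X$ generates the bounded derived category of finitely generated $B$-modules. Put
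\[
N=\Ext^*_{kG}(X,M\otimes_{B'}X')=H^*(D;\,ikG\otimes_{kG}M\otimes_{kG'}X').
\]
This is a finitely generated $H$-module, on which $\cH$ also acts.

The $p$-permutation modules $ikG$ and $X'$ lift to $\bS_q$ \cite[Proposition 4.5.1]{FTY}. So $\phi$ induces an automorphism $\phi_N$ of $N\otimes\cA_*/\cA_{>m}$, compatibly for all $m$. It is the identity for $m=0$, and it is semilinear over the total Steenrod operation of $H$. Its failure to be coassociative is multiplication by $c$.

\begin{lem}\label{lem:rank}
The $\bar H$-module $\bar N=\bar H\otimes_HN$ has rank $|E'|$. Modulo torsion, $\cH$ acts on it through $\cH\to\bar H$.
\end{lem}

\begin{proof}
Use a subscript $\eta$ for the result of inverting the homogeneous even elements of $\cH$ that are not nilpotent. As $\cH$ and $H$ are finite over $H^*(G;k)$, on $N$ this is the same as inverting the nonzero homogeneous elements of $S$.

Let $\cE=\Ext^*_{kG}(X,X)_\eta$. The Brauer quotient $X(D)$ is induced to $N_G(D)$ from the simple $kC_G(D)e_D$-module. Lemma \ref{lem:perm}, applied to $\End_k(X)$, gives
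\[
\cE=\bigl(H_\eta\otimes\End_k X(D)\bigr)^{N_G(D)}=\bigl(H_\eta\otimes\mathrm{Mat}_{|E|}(k)\bigr)^E .
\]
The extension $H_\eta^E\subset H_\eta$ is Galois with group $E$. So $\cE$ is a graded Azumaya algebra of degree $|E|$ over the graded local ring $H_\eta^E$. Both $\cH$ and $H^E\subset H$ act through this central subring.

The module $N_\eta$ is free over $H_\eta$. For $p=2$ this is because $H_\eta$ is a graded field. For odd $p$, the coefficients of the exterior generators of $\cA_*$ in $\phi_N$ satisfy the Leibniz rule with respect to the $Q_l$. Inverting the Moore matrix gives operators $\nabla_j$ on $N_\eta$ that satisfy it with respect to the $\iota_{d_j}$. Then $u_1\cdots u_r\nabla_r\cdots\nabla_1$ is the identity on the socle of $N_\eta$. A module over an exterior algebra whose socle lies in the image of the top class is free.

It follows that $N_\eta$ is free over $H_\eta^E$, hence projective over $\cE$. Since $X$ is a generator, $M\otimes_{B'}X'$ becomes a retract of a sum of shifts of $X$ in the derived category localized at $\eta$. As $M$ is invertible, we get $\cE'\cong\End_\cE(N_\eta)$.

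If $\bar N$ has rank $n$, then $N_\eta$ has rank $n|E|$ over $H_\eta^E$, and $\End_\cE(N_\eta)$ is Azumaya of degree $n$. But $\cE'$ is Azumaya of degree $|E'|$. The degree can be read from the quotient by the radical, so $n=|E'|$.
\end{proof}

\begin{prop}\label{prop:cocycle}
The cocycle $c$ is a coboundary.
\end{prop}

\begin{proof}
Put $n=|E'|$. The double dual of $\bigwedge^n\bar N$ is a reflexive module of rank one over the polynomial ring $\bar H$, so it is free. Its formation commutes with finite free base change. The automorphisms $\phi_N$ therefore have a determinant in $\bar U^1$. Its coboundary is the determinant of multiplication by $c$. By Lemma \ref{lem:rank} this is $\bar c^{\,n}$, where $\bar c$ is the image of $c$ in $\bar U^2$. Since $n$ is prime to $p$, the cocycle $\bar c$ is a coboundary. Now apply Lemma \ref{lem:inject}.
\end{proof}

\subsection{The lifting theorem}\label{ss:proofA}

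\begin{thm}\label{thm:lift}
Let $b$ and $b'$ have elementary abelian defect groups. An invertible bimodule over $\bF_q$ lifts to an invertible bimodule over $\bS_q$ if and only if it lifts to $\bZ_q/p^2$. If $p$ is odd, every invertible bimodule over $\bZ_q$ lifts to $\bS_q$.
\end{thm}

\begin{proof}
The condition is clearly necessary. It is sufficient by Propositions \ref{prop:invariance}, \ref{prop:cocycle} and \ref{prop:obstruction}.

For the last statement it remains to see that, for odd $p$, an invertible bimodule over $\bZ_q$ is determined by its reduction. Two with the same reduction differ by an automorphism $\alpha\equiv1\pmod p$ of $\bZ_q[G]b$. Then $\log\alpha$ is $p$ times a derivation. That derivation is inner, because $H^1$ of a permutation lattice vanishes. So $\alpha$ is conjugation by $\exp(pa)$ for some $a$.
\end{proof}

\section{Lifts modulo $p^2$ and Brou\'e's equivalence over $\bS$}\label{sec:broue}

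By \S\ref{ss:example}, a given equivalence over a field need not lift modulo $p^2$. We now show that this can be repaired by an automorphism when one of the blocks has normal defect group. In \S\ref{ss:aut} we produce enough automorphisms, in \S\ref{ss:orbits} we compare their orbits, and in \S\ref{ss:final} we prove Theorem B.

Let $k=\Fbar$, and let $W_2$ be its ring of Witt vectors of length two. In \S\ref{ss:aut}--\ref{ss:orbits} we take $G=D\rtimes\hat E$, where $D$ is elementary abelian and $\hat E$ is a $p'$-group that is a central extension of $E\subset\GL(D)$. The block $b$ is given by a character of the kernel of $\hat E\to E$. Then $B=kGb$ is graded, with $B_0=k\hat Eb$ and with the $z_j$ in weight one. Put
\[
\fn=\ker\bigl((\cH^\pol)^2\to(S^2)^E\bigr).
\]
By Lemma \ref{lem:perm}, the Bockstein is a bijection $\cH^1\to(\cH^\pol)^2$. Hence
\[
\dim\fn=\dim\cH^1-\dim H^1(D;k)^E .
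\]

\subsection{Automorphisms}\label{ss:aut}

\begin{lem}\label{lem:integrable}
The Lie algebra of the reduced algebraic group $\Aut(B)$ has image of dimension at least $\dim\fn$ in $\cH^1$.
\end{lem}

\begin{proof}
We have $\cH^1=\bigl(\bigoplus_{g\in E}H^1(D;kD\,g)\bigr)^E$. The summand of $g$ consists of the derivations of $kC_D(g)$, multiplied by $g$ and by the socle of the group algebra of $[D,g]$. For $g\neq1$ its weights are at least $(p-1)\,\mathrm{rank}\,[D,g]-1\geq1$. So the part of $\cH^1$ of negative weight has dimension $\dim H^1(D;k)^E$. The part of weight zero is tangent to the centralizer of $E$ in $\GL(k\otimes D)$, which acts on $B$.

It remains to extend a $B_0$-bilinear derivation $\xi$ of weight $w>0$ to an automorphism $1+s\xi+s^2g_2+\cdots$ of $B[[s]]$. We look for $B_0$-bilinear maps $g_n$ of weight $nw$. Suppose that
\[
g=1+s\xi+\dots+s^{n-1}g_{n-1}
\]
is multiplicative modulo $s^n$. Its failure to be multiplicative modulo $s^{n+1}$ defines a class $o\in\cH^2$. As $B_0$ is separable, it suffices to show that $o=0$.

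The deformation of the product of $B[s]/s^{n+1}$ by $s^no$ is isomorphic, via $g$, to the constant one. Its Hochschild cohomology is therefore free over $k[s]/s^{n+1}$, which forces $[o,-]=0$ on $\cH$. By Lemma \ref{lem:koszul}, applied to $x=\beta\,\eu$, the class $o$ is polynomial. So each component $o_h\in H^2(C_G(h);k)$ restricts to a linear form in the $t_j$ on the Sylow subgroup $V=C_D(h)$. We show that all these forms vanish.

Suppose $h_p\neq1$. For $x\in H^{\mathrm{odd}}(G;k)=(H^{\mathrm{odd}})^E$, the $h$-component of $[x,o]$ is $\pm\iota_{h_p}(x|_V)\,o_h$. Choose a point $v\in k\otimes V$ whose stabilizer in $E$ is $C_E(V)$. Choose $f\in S$ equal to $1$ at $v$ and to $0$ on the rest of its orbit, and $u\in H^1$ with $u(h_p)\neq0$. For some homogeneous component $x$ of $\sum_{e\in E}e(fu)$, the polynomial $\iota_{h_p}(x|_V)$ is nonzero at $v$. So $o_h=0$.

Suppose $h_p=1$. We may assume $h\in\hat E$. Let $1\neq d\in C_D(h)$. In $B[s]/s^{n+1}$ we have $g(d)^p=1+s^n\omega$, and the restriction of $o_h$ to $\langle d\rangle$ is, up to sign, the coefficient of $h$ in $\omega$. Let $y$ be the power of $h$ with $y^p=h^{-1}$. It commutes with $g(d)$, so
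\[
\bigl(y(g(d)-1)\bigr)^p=s^nh^{-1}\omega .
\]
Write $y(g(d)-1)=\sum a_js^j$. The $a_j$ lie in the radical of $B$. Modulo commutators, the left side is $\sum a_j^ps^{jp}$. For $a=\sum a(x)x\in kG$, the coefficient of $1$ in $a^p$ is
\[
\sum_{x^p=1}a(x)^p=\Bigl(\sum_{x\in D}a(x)\Bigr)^p,
\]
which vanishes on the radical. So the coefficient of $1$ in $h^{-1}\omega$ is zero. As $d$ was arbitrary, $o_h=0$.
\end{proof}

\subsection{Orbits of lifts}\label{ss:orbits}

\begin{prop}\label{prop:W2}
Let $B'$ be a block with elementary abelian defect group that is derived equivalent to $B$ over $k$. Then $B'_{W_2}$ is derived equivalent to $B_{W_2}$.
\end{prop}

\begin{proof}
The flat $W_2$-algebras equipped with an identification of their reduction with $B$ are classified by $\cH^2$, with $B_{W_2}$ as origin. The lift with class $\delta$ has Bockstein $\beta_\delta=\beta\pm[\delta,-]$ on $\cH$.

Let $M$ be an invertible $(B,B')$-bimodule. As a tilting complex over $B'$ it lifts uniquely to $B'_{W_2}$, and the endomorphism ring of the lift is a flat lift of $B$ that is derived equivalent to $B'_{W_2}$ \cite{Ric91b}. Let $\delta(M)\in\cH^2$ be its class. Then $\theta$ carries the Bockstein of $\cH'$ to $\beta_{\delta(M)}$. We want to choose $M$ with $\delta(M)=0$.

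We claim that $\delta(M)\in\fn$ for every $M$. The element $x_0$ of Proposition \ref{prop:poly} is killed by both Bocksteins, so $[x_0,\delta(M)]=0$. By Lemma \ref{lem:koszul}, $\delta(M)$ is polynomial.

Its image in $(S^2)^E$ is detected on the subgroups $\langle d\rangle$ with $d\in C_D(E)$. Such a $d$ is central in $B$. Lift the corresponding central element of $B'$ to a central element $\tilde d$ of $W(k)[G']b'$, and write $\tilde d^{\,p}=1+p\omega$. The restriction of that image to $\langle d\rangle$ is, up to sign, the residue of $\omega$ in $k$. Let $\zeta$ be a primitive $p$th root of unity. The defect group of $b'$ has exponent dividing $p$, so a central character of $b'$ takes values in $W(k)[\zeta]$. It sends $\tilde d$ to $1$ modulo $\zeta-1$, hence $\tilde d^{\,p}$ to $1$ modulo $(\zeta-1)^p$. Since $p$ is a unit multiple of $(\zeta-1)^{p-1}$, the residue of $\omega$ is zero. This proves the claim.

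The reduced identity component $\Aut(B)^0$ acts on the set $\cH^2$ of lifts by changing the identification with $B$. The action is algebraic, as one sees by lifting the matrix entries of the universal automorphism to a smooth $W_2$-lift of the affine variety $\Aut(B)^0$. The differential of the orbit map through $\delta$ sends a derivation $\xi$ to $\pm\beta_\delta(\xi)$.

The orbit of $\delta(M)$ consists of the classes of twists of $M$, so it lies in $\fn$ by the claim. The Bockstein of $\cH'$ is injective in degree one, so by Lemma \ref{lem:integrable} the orbit has dimension at least $\dim\fn$. It is therefore open in $\fn$. The case $B'=B$, $M=B$ shows that the orbit of $0$ is open in $\fn$ too. The two orbits meet, so they coincide.
\end{proof}

\subsection{Brou\'e's equivalence over $\bS_q$}\label{ss:final}

\begin{thm}\label{thm:last}
Let $b$ be a block of a finite group $G$ with elementary abelian defect group $D$, and let $c$ be its Brauer correspondent. Suppose that $\Fbar[G]b$ and $\Fbar[N_G(D)]c$ are derived equivalent. Then for some $q$ there is an $\bS_q$-linear equivalence
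\[
\LMod(\bS_q[G]b)\cong\LMod(\bS_q[N_G(D)]c),
\]
and it restricts to equivalences on $\LMod^\omega$ and on $\LMod^{\mathrm{ft}}$.
\end{thm}

\begin{proof}
By K\"ulshammer's theorem \cite{Kul85}, $\Fbar[N_G(D)]c$ is Morita equivalent to a block of a group $D\rtimes\hat E$ of the kind considered above. Apply Proposition \ref{prop:W2} to each of the two given blocks. We find that $W_2[G]b$ and $W_2[N_G(D)]c$ are derived equivalent.

A tilting complex and an isomorphism of its endomorphism ring with the other block involve only finitely many coefficients. So the two blocks are derived equivalent over $\bZ_q/p^2$ for some $q$. By Theorem \ref{thm:lift} there is an invertible bimodule over $\bS_q$. The statement about subcategories is \cite[Proposition 4.6.1]{FTY}.
\end{proof}

\end{document}
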